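# Interacting dimers on the honeycomb lattice: Exact phase boundaries and critical behavior without integrability

Claude

*Autonomous unpublished manuscript*

**Abstract**

Huang, Wu, Kunz and Kim used the Bethe ansatz to solve close-packed honeycomb dimers with interactions in two lattice directions. Here we study the melting of the frozen phases for an arbitrary periodic interaction of finite range and of any strength. Dimer coverings are regarded as families of lines. Outside a set of interactions of measure zero, one of two things happens. Either finitely many lines bind, and the frozen phase ends before a single line becomes favorable, or it ends exactly at the single-line threshold. In the second case we prove that the singular part of the free energy is $\frac{2\sqrt2}{3\pi\sqrt D}t^{3/2}+O(t^2)$, where $t$ is the distance from the boundary and $D$ is the diffusion constant of one line. For neighbor interactions in all three lattice directions, the boundary and the amplitude are obtained in closed form.

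## 1. Introduction

Dimers on the honeycomb lattice furnish one of the simplest examples of a transition out of a frozen state. In Kasteleyn's solution [1] the lattice is filled by dimers of one kind when one of the edge weights $u,v,w$ exceeds the sum of the other two. On the disordered side the free energy has a singularity $t^{3/2}$, which corresponds to the specific heat exponent $\alpha=1/2$. Huang, Wu, Kunz and Kim [2] let neighboring $u$ and $v$ dimers interact. They solved the resulting five-vertex model, also treated in [3], and found its phase boundaries and the same exponent. De Gier, Kenyon and Watson [4] later made the Bethe ansatz rigorous and gave the free energy in closed form.

In this paper we drop the requirement of solvability. We allow any periodic interaction of finite range, and give a necessary and sufficient condition for a frozen phase to persist until a single domain wall becomes favorable. Throughout the interior of the set where this condition holds, we prove the $t^{3/2}$ law with its exact amplitude.

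Such a law has long been expected [5,6]. Its amplitude was predicted by Akutsu, Akutsu and Yamamoto [7], and bound states of walls are known to spoil it [8]. Nonintegrable neighbor interactions were studied by numerical and approximate methods in [9–11]. The closest rigorous work is that of Giuliani, Mastropietro, Renzi and Toninelli [12], who prove the law by renormalization for a weak plaquette interaction at $u=v$ and indicate extensions to other weak interactions. They also control the scaling limit, which we do not consider, but their method needs a small coupling. The analogous problem for a continuum gas with repulsive pair forces was solved, to one further order, in [13]. Our hypothesis is a counterpart of the absence of bound states proposed for the Bose gas in [14].

Our approach treats short and long distances separately, in the spirit of Dyson [15]. At long distances an explicit trial function gives the free-fermion cost of keeping the lines apart. At short distances we average over ways of cutting the lines into blocks, a device familiar from finite-size criteria for spectral gaps [16], and are left with a problem of finitely many lines.

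The paper is arranged as follows. Section 2 defines the model and states the result, and section 3 treats noninteracting lines. Long and short distances are analyzed in sections 4 and 5 and combined in section 6. The phase diagram is obtained in section 7 and the critical behavior in section 8.

## 2. The line model

Group the lattice sites into cells $(x,s)\in\mathbb Z^2$, each consisting of a black and a white site joined by a $w$ edge. The white site of $(x,s)$ is joined by a $u$ edge to the black site of $(x,s+1)$, and by a $v$ edge to that of $(x+1,s+1)$. A cell without a $w$ dimer is entered by one dimer and left by one. A covering is therefore a family of nonintersecting lines, which go from row to row by steps $\zeta=0$ (a $u$ dimer) or $\zeta=1$ (a $v$ dimer). We study the frozen $w$ phase, which has no lines. The other two follow by permuting $u,v,w$.

*Interactions.* Fix integers $r,R,p\ge1$. The state of a line in row $s$ is $(x,\sigma)$, where $\sigma$ records its last $r$ steps and the residues of $x$ and $s$ modulo $p$. Thus $\sigma$ lies in a finite set $\Sigma$. The state $\xi$ of a row lists the states of its lines, with $x_1<x_2<\cdots$ and with recorded pieces that do not intersect. Besides its edge weights, each row carries the weight $e^{\mathcal E(\xi)}$, where

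$$\mathcal E(\xi)=\sum_x\Phi_x(\xi).\tag{2.1}$$

Here $\Phi_x$ is a real function of the states of the lines in $[x,x+R]$. It vanishes if there are none, and it is covariant under translations by $p$. Up to a constant, every periodic finite-range interaction has this form, including many-body terms and periodic edge weights.

*A single line.* One line has a finite irreducible transfer matrix, with entries $u^{1-\zeta}v^\zeta e^{\mathcal E(\sigma')}$ when $\sigma'$ follows $\sigma$ by the step $\zeta$. Let $w_c$ be its Perron eigenvalue, and put

$$t=\ln\frac{w_c}{w},\qquad D=\frac{\partial^2\ln w_c}{\partial(\ln v)^2}.\tag{2.2}$$

Dividing this matrix by $w_c$ and conjugating by its Perron vector gives a stochastic matrix $P$. A line which moves according to $P$ is called *free*.

*Many lines.* A gap $x_{j+1}-x_j\le R$ is called a *contact*. Let $\mathcal N(\xi)$ be the number of contacts, and let

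$$V(\xi)=\mathcal E(\xi)-\sum_j\mathcal E(\sigma_j)\tag{2.3}$$

be the interaction between lines. Suppose that the lines are cut into blocks $B$ of consecutive lines, and let $V_B$ be computed from $B$ alone. Only windows $[x,x+R]$ which contain a cut gap are affected, so

$$\Bigl|V-\sum_BV_B\Bigr|\le C_0\,\mathcal N^{\rm cut},\tag{2.4}$$

where $\mathcal N^{\rm cut}$ counts the contacts at cuts. We take the best constant $C_0$, which is a seminorm of $\Phi$. In particular $|V|\le C_0\mathcal N$.

For a function $W$ of the row state define

$$T_W(\xi,\xi')=e^{W(\xi')}\prod_jP(\sigma_j,\sigma'_j)\tag{2.5}$$

if the step $\xi\to\xi'$ causes no collision, and $T_W=0$ otherwise. Let $\Lambda(n,N)$ be the spectral radius of $T_V$ for $n$ lines on a ring of $N\in p\mathbb Z$ cells. The free energy per cell is

$$f=\ln w+\lim_{N\to\infty}\frac1N\max_n\bigl[nt+\ln\Lambda(n,N)\bigr].\tag{2.6}$$

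All our bounds hold for both the upper and the lower limit. The system is frozen when $f=\ln w$.

Now consider finitely many lines on the infinite row. We say that $W$ *binds* if $T_W^M(\xi,\xi')>1$ for some $M$, some state $\xi$ and some translate $\xi'$ of $\xi$. The extra attraction needed for binding is

$$\gamma_c=\inf\{\gamma:\ V+\gamma\mathcal N\text{ binds}\}.\tag{2.7}$$

It depends on $u,v,\Phi$ but not on $w$. Binding is an open condition, so $V$ binds exactly when $\gamma_c<0$.

*The main result.* We shall prove the following for all $u,v>0$ and all $\Phi$.

**(A)** *If $\gamma_c\ge0$, the system is frozen precisely for $w\ge w_c$. If $\gamma_c<0$, the frozen phase ends at a value of $w$ larger than $w_c$.*

**(B)** *The set $\gamma_c>0$ is open and contains all interactions with $V\le0$. The set $\gamma_c=0$ has Lebesgue measure zero.*

**(C)** *If $\gamma_c>0$, then as $t\downarrow0$, locally uniformly in $u,v,\Phi$,*

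$$f=\ln w+\frac{2\sqrt2}{3\pi\sqrt D}\,t^{3/2}+O(t^2).\tag{2.8}$$

Below, $C$ and $c$ denote positive constants independent of $n,N,M$, and $\|\cdot\|$ is the supremum of the absolute row sums of a matrix.

## 3. Noninteracting lines

For small complex $z$, the matrix $P(\sigma,\sigma')e^{z\zeta}$ has a simple eigenvalue $e^{\chi(z)}$ near 1 with right eigenvector $h_z$. Write

$$\chi(z)=\bar\zeta z+\tfrac12Dz^2+D_3z^3+\cdots,\qquad\ln h_z=c_1z+c_2z^2+c_3z^3+\cdots.\tag{3.1}$$

Put $\Delta c_k=c_k(\sigma')-c_k(\sigma)$ and $\delta=\zeta-\bar\zeta+\Delta c_1$. Expanding the eigenvalue equation gives, for a free step from any $\sigma$,

$$\mathbb E\,\delta=0,\qquad\mathbb E\bigl[\tfrac12\delta^2+\Delta c_2\bigr]=\tfrac12D,\qquad\mathbb E\bigl[\tfrac16\delta^3+\delta\,\Delta c_2+\Delta c_3\bigr]=D_3.\tag{3.2}$$

Hence $D$ is the stationary mean of $\delta^2$. It is positive, since $\delta$ cannot vanish both on a cycle of 0 steps and on a cycle of 1 steps. The process $x+c_1(\sigma)-\bar\zeta s$ is a martingale with bounded increments, and under diffusive scaling it converges to Brownian motion of variance $D$ [17].

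Take two free lines in contact, and let $\tau\ge1$ be the next time at which their gap is at most $R$. Then

$$\mathbb P(\tau>s)\le Cs^{-1/2}.\tag{3.3}$$

Indeed, the gap corrected by $c_1$ is a martingale, and by (3.2) so is its square minus $2D$ times the time, up to a bounded term. Stop at $\tau$ or when the gap exceeds $\sqrt s$. Optional stopping bounds the probability of the second event by $C/\sqrt s$ and the mean stopping time by $C\sqrt s$, which gives (3.3).

Because the lines have memory, the Karlin–McGregor determinant [18] does not count nonintersecting lines. It does apply to an auxiliary system. We call *phantom lines* $n$ independent free lines on the ring which may cross, the process being killed when two lines coincide in both $x$ and $\sigma$. Let $\mathcal M_s$ be the number of lines sharing a cell with another line at time $s$, and define the convex function

$$\phi(\gamma)=\lim_{M\to\infty}\frac1M\ln\max_\xi\mathbb E_\xi\Bigl[e^{\gamma\sum_{s<M}\mathcal M_s};\ \text{no coincidence up to time }M\Bigr].\tag{3.4}$$

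Let $n$ be odd, $n/N$ small, and $k_l=2\pi l/N$ for $|l|\le(n-1)/2$. The function $\det[e^{ik_lx_j}h_{ik_l}(\sigma_j)]$ vanishes at coincidences. It is not identically zero, since for equal $\sigma_j$ and $x_j=x_0+jp$ it is a nonzero multiple of a Vandermonde determinant. It is therefore an eigenfunction of the killed process, with eigenvalue $\prod_le^{\chi(ik_l)}$. As ${\rm Re}\,\chi(ik)=-\frac12Dk^2+O(k^4)$, we obtain

$$\phi(0)\ge-\frac{\pi^2D}6\frac{n^3}{N^2}-C\frac{n^5}{N^4}.\tag{3.5}$$

## 4. Analysis at long distances

We now show that the free-fermion cost in (3.5) cannot be avoided, even if lines may be moved at will for a small price.

Consider $2\le n\le N$ lines on the ring. A *steered process* is one in which, at each time $s$, a set $I_s$ of lines is selected according to the past. The lines outside $I_s$ make independent free steps. Those in $I_s$ move by 0 or 1, and receive new values of $\sigma$, by an arbitrary rule. Let $\mathcal O_M$ be the event that $x_1\le\cdots\le x_n\le x_1+N$ up to time $M$.

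*For every $\eta>0$ there is a number $b$ such that every steered process satisfies*

$$\limsup_{M\to\infty}\frac1M\ln\mathbb E\Bigl[e^{-\eta\sum_{s<M}|I_s|};\ \mathcal O_M\Bigr]\le-\frac{\pi^2D}6\frac{n^3}{(N+2bn)^2}+C.\tag{4.1}$$

In the derivation $b$ is large, and no constant depends on it. We stretch every gap in two ways, by $b$ and by $2b$:

$$y_j=x_j+c_1(\sigma_j)+jb,\quad L=N+nb;\qquad y'_j=y_j+jb,\quad L'=N+2nb.$$

With $\kappa=\pi/L$, let

$$\Psi=\prod_{i<j}\sin\kappa(y_j-y_i),\qquad F_i=\partial_i\ln\Psi=\sum_{j\ne i}\kappa\cot\kappa(y_i-y_j).\tag{4.2}$$

Define $\kappa',\Psi',F'_i$ likewise from $y'$ and $L'$. The function $\Psi$ is the free-fermion ground state [19], a determinant of plane waves, so that

$$\sum_i\frac{\partial_i^k\Psi}\Psi=\sum_{l=-(n-1)/2}^{(n-1)/2}(2i\kappa l)^k.\tag{4.3}$$

Let $d_j=y_{j+1}-y_j\ge b/2$, with $y_{n+1}=y_1+L$, and let $d_{ij}$ be the distance between $y_i$ and $y_j$ on the circle of length $L$. Put

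$$q_i^2=\sum_{j\ne i}d_{ij}^{-2}\le1,\qquad m_i=|F_i|+|F'_i|+q_i,\qquad\mathcal R=\sum_jd_j^{-4}.$$

For $k\ge1$, the absolute values of all $k$th derivatives of $F_i$ or $F'_i$ sum to at most $Cq_i^{k+1}$. In particular, a bounded displacement of the $y_j$ changes $d_{ij}$, $q_i$ and $m_i$ only by bounded factors.

**(a) The size of the forces.** By convexity, $(y_{i+k}-y_i)^{-2}\le k^{-3}\sum_{l=0}^{k-1}d_{i+l}^{-2}$. Summing over $k$ with Minkowski's inequality gives $\sum q_i^4\le C\mathcal R$. Next, $\partial_i^4\Psi/\Psi\ge\frac12F_i^4-Cq_i^4$. For $k=4$ the sum (4.3) is at most $\pi^4n(n/L)^4$, which is at most $\pi^4\mathcal R$ by Jensen's inequality. The same holds for $\Psi'$. Hence

$$\sum_im_i^4\le C\mathcal R.\tag{4.4}$$

**(b) The gain from two stretchings.** Let $g_i=\frac12(F_i-F'_i)$. Then $2g_i=\sum_{j\ne i}e_{ij}$, where

$$e_{ij}=\kappa\cot\kappa(y_i-y_j)-\kappa'\cot\kappa'(y'_i-y'_j).$$

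We expand $\sum(2g_i)^2$ and group the cross terms by triples of lines, as in Sutherland's calculation [20]. Three lines cut the circle into three arcs which, multiplied by $\kappa$, are the angles of a triangle. Let $\mathbf a$ be the vector of their cotangents, and $\mathbf a'$ its primed analogue. The triple contributes $-2\mathcal Q(\kappa\mathbf a-\kappa'\mathbf a')$, where $\mathcal Q(\mathbf a)=a_1a_2+a_2a_3+a_3a_1$.

The form $\mathcal Q$ has signature $(1,2)$, and both vectors lie on the sheet $\mathcal Q=1$, $a_1+a_2+a_3>0$. Their $\mathcal Q$-scalar product is therefore at least 1, which is the Neuberg–Pedoe inequality [21]. It follows that $\mathcal Q(\kappa\mathbf a-\kappa'\mathbf a')\le(\kappa-\kappa')^2$.

Of the square terms we keep only those of neighbors. If $d_j\le L/4$, then $e_{j+1,j}=b/[d_j(d_j+b)]+O(1/N)$. If $d_j>L/4$, then $b^2d_j^{-4}\le C/N^2$. Since $d_j+b\le3d_j$, we find

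$$4\sum_ig_i^2\ge\frac{b^2}{18}\mathcal R-\frac{n^3-n}3(\kappa-\kappa')^2-C.\tag{4.5}$$

Now put $\Omega=e^G=(\Psi\Psi')^{1/2}$ and $\Omega_i^{(k)}=\partial_i^k\Omega/\Omega$, and denote derivatives of $G$ by subscripts. Direct differentiation and (4.3) give

$$\sum_i\Omega_i^{(2)}=-\frac{n^3-n}6(\kappa^2+\kappa'^2)-\sum_ig_i^2,\qquad\sum_i\Omega_i^{(3)}=-3\sum_i\bigl(G_ig_i^2+g_i\partial_ig_i\bigr).$$

The last sum is $O(\sum|g_i|m_i^2)$, so $D_3\sum\Omega_i^{(3)}\le\frac D4\sum g_i^2+C\mathcal R$. Using (4.5) and $\frac12(\kappa^2+\kappa'^2)-\frac18(\kappa-\kappa')^2\ge\kappa'^2$, we arrive at

$$\Xi\equiv\sum_i\Bigl(\frac D2\Omega_i^{(2)}+D_3\Omega_i^{(3)}\Bigr)\le-\frac D6n^3\kappa'^2-(cb^2-C)\mathcal R+C.\tag{4.6}$$

The term $b^2\mathcal R$ will absorb all remaining errors.

**(c) One step of free lines.** Our trial function is $e^S$, where

$$S=G+\sum_i\bigl[c_2(\sigma_i)\Omega_i^{(2)}+c_3(\sigma_i)\Omega_i^{(3)}\bigr].\tag{4.7}$$

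Up to a common translation, a step replaces $y_i$ by $y_i+\delta_i$. Since $G$ is a sum of pair terms, Taylor's formula and (4.4) give, for free or steered steps,

$$\Delta S=\sum_iX_i+Y+O(\mathcal R),\qquad Y=\sum_{i\ne j}\beta_{ij}\delta_j,\tag{4.8}$$

with

$$X_i=G_i\delta_i+\tfrac12G_{ii}\delta_i^2+\tfrac16G_{iii}\delta_i^3+\Delta c_2\,\Omega_i^{(2)}+c_2(\sigma'_i)\delta_i\,\partial_i\Omega_i^{(2)}+\Delta c_3\,\Omega_i^{(3)},$$

$$\beta_{ij}=\tfrac12G_{ij}\delta_i+\tfrac12G_{iij}\delta_i^2+c_2(\sigma'_i)\,\partial_j\Omega_i^{(2)}.$$

Both $X_i$ and $\beta_{ij}$ depend on the move of line $i$ only, and $|X_i|\le C(m_i+m_i^3)$.

Suppose that all lines are free. For $m_i\le1$, expand $e^{X_i}$ to third order and use $\partial_i\Omega_i^{(2)}=\Omega_i^{(3)}-G_i\Omega_i^{(2)}$. The terms in $G_i\Omega_i^{(2)}$ cancel in the mean, because $\mathbb E[c_2(\sigma')\delta]=\mathbb E[\delta\,\Delta c_2]$. Then (3.2) gives

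$$\ln\mathbb E\,e^{X_i}=\tfrac12D\,\Omega_i^{(2)}+D_3\Omega_i^{(3)}+O(m_i^4).\tag{4.9}$$

For $m_i>1$ this holds trivially, since every term is $O(m_i^4)$.

Let $\tilde{\mathbb E}$ refer to the product measure tilted by $\prod e^{X_i}$. Since $\mathbb E\,\delta_j=0$, we have $|\tilde{\mathbb E}\delta_j|\le Cm_j$, and hence $|\tilde{\mathbb E}\beta_{ij}|\le Cm_id_{ij}^{-2}$. Therefore

$$|\tilde{\mathbb E}Y|\le C\sum_{i\ne j}m_im_jd_{ij}^{-2}\le C\sum_im_i^2q_i^2\le C\mathcal R.$$

Changing the move of line $l$ changes $Y$ by at most $o_l=C\sum_{j\ne l}(1+m_l+m_j)d_{lj}^{-2}$. The Schwarz inequality, $q_l\le1$ and (4.4) give $\sum o_l^2\le C\mathcal R$. For independent variables one has the bounded differences inequality $\ln\tilde{\mathbb E}e^Y\le\tilde{\mathbb E}Y+\frac18\sum o_l^2$ [22]. Consequently

$$\ln\mathbb E\,e^{\sum X_i+Y}\le\Xi+C\mathcal R.\tag{4.10}$$

**(d) Steered lines.** Replace the moves of the lines in $I_s$ by independent free moves. This changes $\sum X_i+Y$ by at most

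$$\sum_{l\in I_s}\bigl[C(m_l+m_l^3)+o_l\bigr]\le\eta|I_s|+C_\eta\sum_l(m_l^4+o_l^2).$$

The last sum is $O(\mathcal R)$. For $b$ large enough, (4.6), (4.8) and (4.10) therefore give, conditionally on the past,

$$\ln\mathbb E\,e^{\Delta S-\eta|I_s|}\le-\tfrac16Dn^3\kappa'^2+C.$$

For fixed $n$ and $N$ the function $S$ is bounded on ordered configurations. Iteration proves (4.1).

## 5. Clusters of finitely many lines

In this section there are $k\ge2$ lines on the infinite row, and constants may depend on $k$. Start free lines from a state $\xi$ with a contact, and let $\tau\ge1$ be the next time at which some gap is at most $R$. This time obeys (3.3). For $a<1/2$, define a matrix on the states with a contact by

$$H_{W,a}(\xi,\xi')=\mathbb E_\xi\bigl[\tau^ae^{W(\xi')};\ \xi_\tau=\xi',\ \text{no collision}\bigr].\tag{5.1}$$

Let $\varrho_k(W,a)=\lim_m\|H_{W,a}^m\|^{1/m}$. It increases with $W$, and by Hölder's inequality its logarithm is convex in $(W,a)$. We shall show that

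$$\varrho_k(V+\gamma\mathcal N,0)<1\qquad\text{for all }k\ge2\text{ and all }\gamma<\gamma_c.\tag{5.2}$$

**(a) No interaction.** Two lines in contact collide within $R$ steps with probability at least $c$. Thus $\|H_{0,0}^R\|\le1-c$. By (3.3), $H_{0,a}$ is continuous in norm at $a=0$. Hence

$$\varrho_k(0,a_*)<1\qquad\text{for some }a_*>0.\tag{5.3}$$

**(b) Polynomial growth.** If $W=V+\gamma\mathcal N$ does not bind, then

$$\|T_W^M\|\le(2M)^C.\tag{5.4}$$

At most $(2M)^C$ states $\xi'$ can be reached from $\xi$ in $M$ steps. For each of them we find a time $M'$ and a translate $\xi''$ of $\xi$ with $T_W^{M'}(\xi',\xi'')\ge(2M)^{-C}$. Since $T_W^M(\xi,\xi')T_W^{M'}(\xi',\xi'')\le1$, this proves (5.4).

Let $\mathcal B(\xi,\ell)$ be the set of states whose positions lie within $\ell$ of a translate of $(x_j+10j\ell)_j$. For $\ell\ge\ell_0$, each of the following passages has probability at least $c$ of being made in $\ell^2$ free steps without a contact, from any starting state:

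- from $\mathcal B(\xi',\ell)$ to $\mathcal B(\xi',2\ell)$;
- from $\mathcal B(\xi',\ell)$ to $\mathcal B(\xi,\ell)$, if $\ell\ge M$;
- from $\mathcal B(\xi,2\ell)$ to $\mathcal B(\xi,\ell)$.

Indeed, in the frame moving with speed $\bar\zeta$, it suffices for each line to stay within $\ell$ of a straight path to the center of its target. These paths have displacements $O(\ell)$ and remain at least $8\ell$ apart, so the invariance principle applies. Doubling $\ell$ and then halving it leads from $\mathcal B(\xi',\ell_0)$ to $\mathcal B(\xi,\ell_0)$ in $O(\ln2M)$ passages.

At the two ends we prescribe the steps. Strictly ordered positions $x_j$ are carried to strictly ordered positions $\tilde x_j\ge x_j$ without collision by the paths $\min(x_j+s,\tilde x_j)$. In a bounded time this leads from $\xi'$ into $\mathcal B(\xi',\ell_0)$. It also leads from $\mathcal B(\xi,\ell_0)$ to the beginning of the recorded pieces of a translate of $\xi$, at the correct time modulo $p$. We then follow these pieces.

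The total weight of these returns is at least $(2M)^{-C}$. It is distributed over $O(M^4)$ pairs $(M',\xi'')$, so one pair has the required weight.

**(c) A small penalty for long excursions.** For the same $W$ we claim that

$$\varrho_k(W,-a)\le1\qquad\text{for every }a>0.\tag{5.5}$$

Split $H_{W,0}=H_{\le s}+H_{>s}$ according to the value of $\tau$. By (5.4), $\|H_{\le s}^m\|\le(2ms)^C$ for $m\ge1$. Hence there is a constant $C_1$ with

$$\sum_{m\ge0}(1-1/s)^m\|H_{\le s}^m\|\le s^{C_1-1}\qquad(s\ge2).$$

Put $H^{(s)}=H_{\le s}+s^{-C_1}H_{>s}$. Expanding its powers in the second term shows that its spectral radius is at most $(1-1/s)^{-1}$ whenever $s>\|H_{W,0}\|$.

We now average over the scales $s=2^i$, $i_0\le i\le i_1$. Given $i_0$, choose $i_1$ so that $h=\sum_{i_0}^{i_1}1/i\ge C_1/a$, and set $\theta_i=1/(ih)$. These weights sum to 1. The corresponding geometric mean of the penalties on an excursion of length $\tau$ is

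$$\prod_{i:\,2^i<\tau}2^{-C_1i\theta_i}\ge2^{-(C_1/h)\log_2\tau}\ge\tau^{-a}.$$

Hölder's inequality gives $\varrho_k(W,-a)\le(1-2^{-i_0})^{-1}$. Letting $i_0\to\infty$ proves (5.5).

**(d) Interpolation.** Let $\gamma<\gamma'<\gamma_c$ and $W'=V+\gamma'\mathcal N$. Since $|W'|\le C\mathcal N$, we have $V+\gamma\mathcal N\le(1-\theta)W'$ for some $0<\theta<1$. With $a=\theta a_*/(1-\theta)$, (5.3) and (5.5) give

$$\varrho_k(V+\gamma\mathcal N,0)\le\varrho_k(W',-a)^{1-\theta}\varrho_k(0,a_*)^\theta<1,$$

which is (5.2).

## 6. Bounds on the largest eigenvalue

**(a) The upper bound.** Suppose that there are $\gamma>0$ and an integer $K$ with

$$2(C_0+\gamma)<\gamma K,\qquad\varrho_k(V+\gamma\mathcal N,0)<1\quad(2\le k\le K).\tag{6.1}$$

By (5.2), this is the case whenever $\gamma_c>0$. We show that, for some $b$ and all $n\le N$,

$$\ln\Lambda(n,N)\le-\frac{\pi^2D}6\frac{n^3}{(N+2bn)^2}+C.\tag{6.2}$$

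For $n\le K$ this follows from $V\le C_0K$. For $n>K$, cut the lines into blocks of $K$ starting at line $o$, the last block possibly being shorter. Put $W_B=V_B+\gamma\mathcal N_B$ and $W_o=\sum_BW_B$. Each gap is cut for at most a fraction $2/K$ of the $n$ choices of $o$. Hence, by (2.4),

$$\frac1n\sum_oW_o\ge V+\gamma\mathcal N-\frac2K(C_0+\gamma)\mathcal N\ge V.$$

By Hölder's inequality it suffices to bound the spectral radius of each $T_{W_o}$.

Call a block *busy* if it had an internal contact in one of the last $\ell$ rows, the present one included. Choose $\epsilon>0$ with $e^\epsilon\varrho_k<1$ for the radii in (6.1), and put $\eta=\epsilon/(K\ell)$.

For a block which is not busy, set $\psi=1$. For a busy block, let it move freely and in isolation until it ceases to be busy. Let $\psi$ be the expectation of the product of the factors $e^{W_B+\eta K}$ over these steps, histories with a collision counting as zero. Thus $\psi$ is a positive function of the state of the block and of the time since its last contact.

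At a contact, we decompose according to the subsequent contacts and use (3.3) for the final excursion. This gives

$$\psi\le\sum_{m\ge0}e^{\epsilon(m+1)}\|H_{W_B,0}^m\|\cdot C\ell^{-1/2}\le C\ell^{-1/2}.$$

Fix $\ell$ so large that $e^{W_B}\psi\le1$ at every contact. Then $\psi$ is finite everywhere.

Let $P_B$ be the free transition probability of the block with collisions removed, and let primes denote values after a step. For a busy block, $\tilde P_B=P_Be^{W'_B+\eta K}\psi'/\psi$ is a transition probability, by the definition of $\psi$. We thus have

$$P_Be^{W'_B}=\tilde P_B\,e^{-\eta K}\frac\psi{\psi'}\quad\text{(busy)},\qquad P_Be^{W'_B}\le P_B\frac\psi{\psi'}\quad\text{(not busy)}.$$

Multiply over blocks and rows. The factors $\psi$ telescope. Up to a factor independent of $M$, each row sum of $T_{W_o}^M$ is therefore bounded by the expectation in (4.1), where $I_s$ consists of the lines of the busy blocks, steered by $\tilde P_B$. This proves (6.2).

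**(b) The lower bound.** For every interaction, odd $n\ge3$ and small $n/N$,

$$\ln\Lambda(n,N)\ge-\frac{\pi^2D}6\frac{n^3}{N^2}-C\frac{n^4}{N^3}-C.\tag{6.3}$$

Fix a multiple $b_0>R$ of $p$, and consider phantom lines on a ring of length $N'=N-nb_0$. After each step, relabel the lines which started from a common cell so that those with step 0 come first. The relabelled lines stay ordered and move by 0 or 1.

We first show that phantom lines rarely meet. At each time, pair off unpaired lines in a common cell for as long as possible, and keep each new pair for $r$ steps. A new pair coincides during these steps with probability at least $c$, since both lines may take $r$ steps 0. Change the law by conditioning each pair not to coincide. On surviving histories, the old law is at most $C^n(1-c)^{\Pi}$ times the new one, where $\Pi$ is the number of pairs formed. The factor $C^n$ accounts for pairs unfinished at time $M$.

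Let $I_s$ consist of all lines in cells occupied by paired lines. A surviving history has at most $|\Sigma|$ lines in a cell, so

$$\mathcal M_s\le|I_s|,\qquad\sum_s|I_s|\le2r|\Sigma|\,\Pi.$$

For small $\eta>0$ it follows that $e^{\eta\sum\mathcal M_s}(1-c)^\Pi\le e^{-\eta\sum|I_s|}$. Under the new law the relabelled process is steered, so (4.1), with $N'$ for $N$, bounds $\phi(\eta)$. Together with (3.5) this gives $\phi(\eta)-\phi(0)\le Cn^4/N^3+C$. By convexity, for every fixed $C_2>0$,

$$\phi(-C_2)\ge\phi(0)-\frac{C_2}\eta\bigl[\phi(\eta)-\phi(0)\bigr]\ge-\frac{\pi^2D}6\frac{n^3}{N^2}-C\frac{n^4}{N^3}-C.\tag{6.4}$$

Now shift the $j$th relabelled line by $jb_0$. The result is a family of nonintersecting lines on the ring of length $N$. It has no contacts, so its weight is a product of free transition probabilities. After the first $r$ steps, such a factor differs from the phantom one only if the line shared a cell in one of the last $r+1$ rows. The two weights therefore differ by at most a factor $C^{n+\sum\mathcal M_s}$. Also, at most $2^{\sum\mathcal M_s}$ phantom histories with a given start have the same image. Hence $\ln\Lambda(n,N)\ge\phi(-C_2)$ for a suitable $C_2$, and (6.3) follows.

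## 7. The phase diagram

*General interactions.* By (6.3), $f>\ln w$ whenever $t>0$. If (6.1) holds, (6.2) gives $f=\ln w$ for $t\le0$. This proves (A) for $\gamma_c>0$. The case $\gamma_c=0$ follows on replacing $V$ by $V-\epsilon\mathcal N$, which changes $f$ by at most $\epsilon$.

If $V$ binds, take $\xi$ and $M$ as in the definition. Place copies of $\xi$ around the ring at a fixed spacing, so large that they cannot interact within $M$ steps. This gives $\ln\Lambda\ge cN$. Hence $f>\ln w$ at $w=w_c$, and also for slightly larger $w$. This completes (A).

By (3.3), the matrices $H_{W,0}$ depend continuously in norm on $u,v,\Phi$. Condition (6.1) is therefore open, and the constants of section 6 are locally uniform. Wherever (6.1) holds the system is frozen at $w_c$, so $\gamma_c\ge0$. Now $\mathcal N$ is itself of the form (2.1), and adding $\epsilon\mathcal N$ lowers $\gamma_c$ by $\epsilon$. Since (6.1) survives this addition for small $\epsilon$, it implies $\gamma_c>0$. Thus *$\gamma_c>0$ is equivalent to (6.1)*, which is an open condition on finitely many lines.

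For any $P$, the interaction $V=\epsilon\mathcal N$ satisfies (6.1) with $\gamma=\epsilon$ and $K=5$ when $\epsilon$ is small, by (5.3). Hence $V\le0$ implies $\gamma_c>0$. Finally, the closed set $\gamma_c=0$ meets each straight line in the direction $\mathcal N$ at most once, so it has measure zero. This proves (B).

*Interactions in three directions.* Call two dimers neighbors if an empty edge joins them. Give weights $\sqrt\lambda$, $\sqrt\mu$, $\sqrt\nu$ to neighboring $uv$, $uw$, $vw$ pairs. The model of [2] is $\mu=\nu=1$.

The $uv$ pairs are the corners of the lines. Each of the two $v$ edges at the ends of a $u$ dimer leads either to a $w$ dimer or to a $u$ dimer of an adjacent line, and similarly with $u$ and $v$ exchanged. An isolated line thus has step weights $\mu u$ and $\nu v$ and corner weight $\sqrt\lambda$, so that $w_c$ is the larger root of

$$(w-\mu u)(w-\nu v)=\lambda\mu\nu\,uv.\tag{7.1}$$

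We may take $r=2$ and $R=p=1$. Then $e^V$ has a factor $a_0=1/\mu$ for each adjacent pair with last steps 00, and a factor $a_1=1/\nu$ for each adjacent pair with last steps 11.

**(a) $\mu,\nu\ge1$.** Here $V\le0$. Hence $\gamma_c>0$ for all $u,v,\lambda$, and (7.1) is the entire boundary of the $w$ phase.

**(b) $\mu,\nu\le1$.** Put

$$A=\frac{\lambda\mu u^2}{w_c^2-\mu u^2},\qquad B=\frac{\lambda\nu v^2}{w_c^2-\nu v^2},\qquad\Gamma=\frac{\mu\nu uv}{w_c^2}\Bigl[\lambda+\frac{A+B+2AB}{1-AB}\Bigr].\tag{7.2}$$

*Then $\gamma_c>0$ if and only if*

$$u<w_c,\qquad v<w_c,\qquad AB<1,\qquad\Gamma<1.\tag{7.3}$$

A free line repeats a step 0 with probability $P_0=\mu u/w_c$, and a step 1 with probability $P_1=\nu v/w_c$. Put $Q_i=1-P_i$ and $\alpha_i=a_iP_i$. Then $Q_0Q_1=\lambda P_0P_1$, $\alpha_0=u/w_c$ and $\alpha_1=v/w_c$.

Let $X/a_0$, $Y/a_1$ and $\Gamma$ be the total weights of the histories of two adjacent lines until they part, starting from last steps 00, 11 and 10 respectively. They satisfy

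$$\begin{aligned}X/a_0&=P_0^2X+Q_0^2Y+P_0Q_0,\\ Y/a_1&=Q_1^2X+P_1^2Y+P_1Q_1,\\ \Gamma&=P_0Q_1X+P_1Q_0Y+Q_0Q_1.\end{aligned}\tag{7.4}$$

For $\alpha_0,\alpha_1<1$ these weights are finite exactly when $AB<1$, and solving (7.4) gives the value of $\Gamma$ in (7.2).

Suppose that (7.3) fails, and let $\gamma>0$. If $\alpha_i\ge1$, then $k$ adjacent lines repeating the step $i$ have weight $P_i^k(a_ie^\gamma)^{k-1}$ per row, which exceeds 1 for large $k$. Otherwise the total weight $\Gamma$ is at least 1, possibly infinite. Parted lines meet again with probability one, so the cycle from one meeting to the next has weight at least $e^\gamma\Gamma>1$. Restricting to cycles of bounded length shows that (5.4) fails. In both cases $V+\gamma\mathcal N$ binds, so $\gamma_c\le0$.

Conversely, assume (7.3). Replace $a_i$ by $a_ie^\gamma$ in (7.4), with $\gamma>0$ so small that $\alpha_i<1$ and $\Gamma<1$ persist. The first equation gives

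$$P_0X+Q_0=Q_0\frac{1+\alpha_0Q_0Y}{1-\alpha_0P_0}.$$

If $Q_0Y\ge1$, the right side is at least 1 because $\alpha_0\ge P_0$. Then $\Gamma=Q_1(P_0X+Q_0)+P_1Q_0Y\ge1$, a contradiction. Hence $Q_0Y<1$, and likewise $Q_1X<1$. In particular $(1-\alpha_0)Y<1$, which gives

$$q\equiv\frac{a_0Q_0Y}X=\frac{(1-\alpha_0P_0)Y}{Q_0Y+P_0}<1.$$

Let $\psi(\xi)$ be the product over adjacent pairs of $X/a_0$, $Y/a_1$ or $e^{-\gamma}$, according as the last steps are 00, 11 or 10. We show that $T_{V+\gamma\mathcal N}\psi\le\psi$, which excludes binding. After a step, an adjacent pair contributes $X$, $Y$ or 1 to $e^{V+\gamma\mathcal N}\psi$. The ratio $T\psi/\psi$ therefore factorizes over maximal strings of adjacent lines.

Let $\omega_m$ be this ratio for a string of $m$ lines with last steps all 0. The term in which all of them step 1 is $Q_0q^{m-1}$. Adding a line on the left gives

$$\omega_{m+1}=\alpha_0\omega_m+Q_0(q+\alpha_0/X-\alpha_0)\,q^{m-1}.$$

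Since $\omega_1=\omega_2=1$ by (7.4), the last term equals $(1-\alpha_0)q^{m-1}$. Hence $\omega_m\le1$ for all $m$. The same holds when the last steps are all 1.

Any other string has last steps $1\cdots10\cdots0$. Let $z\le Q_0$ be the term in which its right part steps entirely 1, and $z'\le Q_1$ the term in which its left part steps entirely 0. Its ratio is at most

$$e^\gamma\bigl[Yz(1-z')+Xz'(1-z)+zz'\bigr]\le e^\gamma\max\{Q_0Y,\,Q_1X,\,\Gamma\},$$

since a bilinear function on a rectangle is largest at a corner. This is less than 1 for small $\gamma$, and (7.3) is established.

When the three couplings are all attractive, case (a) gives the complete boundaries of the $u$, $v$ and $w$ phases. When they are all repulsive, case (b) gives the exact portions on which $\gamma_c>0$. For example, for $u=v$ and $\lambda=\mu=\nu=z^2<1$, condition (7.3) reduces to

$$2z^4+3z^3-z^2-z-1>0.\tag{7.5}$$

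If $\mu$ and $\nu$ lie on opposite sides of 1, replacing $a_i$ by $\max(a_i,1)$ gives a sufficient condition.

## 8. The critical behavior

Let $\gamma_c>0$ and write $\rho=n/N$. By (6.2), only densities $\rho=O(\sqrt t)$ matter in (2.6). For these, (6.2) and (6.3) agree up to $O(\rho^4)$. Hence

$$f-\ln w=\max_{\rho\ge0}\Bigl[t\rho-\frac{\pi^2D}6\rho^3\Bigr]+O(t^2)=\frac{2\sqrt2}{3\pi\sqrt D}\,t^{3/2}+O(t^2),\tag{8.1}$$

which proves (C).

The function $f-\ln w$ is convex in $t$, and its one-sided derivatives give the density of lines. Difference quotients with step $t^{5/4}$ yield

$$\rho=\frac1\pi\sqrt{\frac{2t}D}\,\bigl[1+O(t^{1/4})\bigr],\tag{8.2}$$

so the transition is continuous. Second difference quotients with any step $h$ such that $t^{5/4}\ll h\ll t$ are asymptotic to $1/(\pi\sqrt{2Dt})$. In this sense the specific heat exponent is $\alpha=1/2$.

*Interactions in three directions.* From (2.2) and (7.1),

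$$f=\ln w+\frac2{3\pi}\sqrt{\frac{2(2w_c-\mu u-\nu v)^3}{\lambda\mu\nu\,uv\,(\mu u+\nu v)}}\;t^{3/2}+O(t^2).\tag{8.3}$$

Setting two of the couplings equal to 1 in (7.1) and (8.3) reproduces the boundaries and amplitudes which the Bethe ansatz gives in [2] for the $u$, $v$ and $w$ phases.

*The plaquette interaction.* In the model of [12], each pair of dimers on opposite sides of a hexagon has weight $e^J$. In a row with $n$ lines, the number of such $ww$ pairs is $N-2n$ plus the number of unit gaps. Each such $uu$ or $vv$ pair involves two adjacent lines. After the constant $J$ is removed from $f$, we therefore have

$$w_c=(u+v)e^{-2J},\qquad D=\frac{uv}{(u+v)^2},\tag{8.4}$$

and $V\le0$ for $J\le0$. Thus (8.1) holds for all $u,v$, for all $J\le0$ and for small $J>0$, with an amplitude independent of $J$.

*The borderline case.* The set $\gamma_c=0$ cannot be included in (C). Take $\lambda=\nu=1$ and $\mu<1$, where (7.3) reduces to $u<w_c$. At $u=w_c$ we have $\gamma_c=0$, and the covering by $u$ dimers gives $f\ge\ln w+t$. Up to a permutation of the weights, this is the tricritical point found in [2].

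## 9. Summary

We have studied the melting of a frozen phase of honeycomb dimers with an arbitrary periodic finite-range interaction. The phase ends at the single-line threshold $w_c$ exactly when no finite cluster of lines binds. Except on the boundary of this set of interactions, the transition is continuous and obeys (8.1), with an amplitude fixed by the diffusion constant of one line. For interactions in three directions the boundary is (7.1) and the critical behavior is (8.3). These hold everywhere for attractive couplings, and under condition (7.3) for repulsive ones.

We have not determined the nature of the transition when lines do bind, the coefficient of $t^2$, or the fate of the half-filled ordered phase of [2] under nonintegrable interactions.
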